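\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hilb}{\mathbf{Hilb}}
\newcommand{\Quot}{\mathbf{Quot}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Brian\c con--Iarrobino conjecture in every dimension]{The Brian\c con--Iarrobino conjecture in every dimension via Hilbert schemes over quotient rings}
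\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C05, 13D07, 13D40, 13P10}
\keywords{Hilbert scheme of points, Quot scheme, tangent space, stable ideal, Clements--Lindstr\"om ring}

\begin{abstract}
In 1978 Brian\c con and Iarrobino conjectured that the $k$-th power of a maximal ideal has the largest tangent space on the Hilbert scheme of $\binom{n+k-1}{n}$ points of affine $n$-space. The case $n=3$ was settled in 2025. We prove the conjecture for all $n$ and in all characteristics, and show that for $n\geq 3$ no other ideal reaches the maximum.

The bound extends to Quot schemes over Clements--Lindstr\"om rings of dimension at least two. For polynomial rings in characteristic zero, we also show that powers of a maximal ideal maximize the dimension of every module of self-extensions.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R=\kk[x_1,\dots,x_n]$, with $n\geq 2$, be a polynomial ring over an algebraically closed field, and let $\mm$ be the ideal of the origin. An ideal $I$ of colength $d$ is a point of the Hilbert scheme $\Hilb^d(\mathbb A^n)$, and the tangent space at this point is $\Hom_R(I,R/I)$.

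Brian\c con and Iarrobino \cite{BI} showed that the largest dimension of these tangent spaces has order of growth $d^{2-2/n}$. They conjectured that, for $d=\binom{n+k-1}{n}$, it is reached at $\mm^k$. Explicitly, the conjecture says that every ideal of this colength satisfies
\[
\dim_\kk\Hom_R(I,R/I)\leq\binom{n+k-1}{n-1}\binom{n+k-2}{n-1}.
\]

For $n=2$ the inequality follows from Fogarty's smoothness theorem \cite{Fog}. For $n=3$, Ramkumar and Sammartano \cite{RS} proved it up to a factor $4/3$, and Mackenzie and Rezaee \cite{MR} then proved it exactly. For other colengths, a second conjecture of \cite{BI} is false \cite{Stu,RS}, and the maximizing ideals are studied in \cite{Rez,RezSab}. As far as we know, the first conjecture has remained open in every dimension $n\geq4$.

We prove it for all $n$, with no hypothesis on the characteristic. For $n\geq3$ we also show that equality holds only for powers of maximal ideals (Corollary~\ref{cor:BI}). This determines the leading term, as $d$ grows, of the largest dimension of a tangent space (Corollary~\ref{cor:asymptotic}). Both statements come from a bound that holds for every length, for Quot schemes of every rank, and over every Clements--Lindstr\"om ring of dimension at least two (Theorem~\ref{thm:main}).

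Our more general setting follows the work of Bertone, Cioffi, Orth and Seiler on Hilbert schemes over quotient rings. In \cite[Section 5]{BCOS}, building on \cite{ABRS}, they treat the ideals of a Cohen--Macaulay monomial quotient as submodules of a free module over the ring of the smallest variables. They bring these submodules into good position by changing only those variables, so that the quotient ring is preserved. Our argument resembles theirs in both respects, though we need none of the theorems of \cite{BCOS}. We change only the two smallest variables (Section~\ref{sec:stable}), and we compare deformations of an ideal with deformations of a module over the plane (Section~\ref{sec:plane}). Slicing a monomial ideal into ideals in two variables is also central to \cite{RS,MR}.

The new step is to estimate both sides of this comparison by removing the socle, one layer at a time. Each layer contributes a product of lengths of linear sections, and nothing is lost at $\mm^k$ (Theorem~\ref{thm:layers}). Linear inequalities for those lengths, which are weak forms of Green's restriction theorem \cite{Green}, then allow the contributions to be summed (Section~\ref{sec:sections}). The main result follows in Section~\ref{sec:main}.

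Among ideals of the same colength, $\mm^k$ is known to have the largest number of generators and the largest Betti numbers \cite{ERV,Val}; see \cite{CS} for related results over Clements--Lindstr\"om rings. In Section~\ref{sec:ext} we show that, in characteristic zero, it also maximizes the dimension of $\Ext^i_R(R/I,R/I)$ for every $i$. The case $i=2$ is the usual obstruction space of the Hilbert scheme.

\section{Preliminaries}\label{sec:prelim}

We order the variables by $x_1<\dots<x_n$ and write $z=x_1$, $y=x_2$ and $P=\kk[y,z]$. All dimensions are taken over $\kk$. Fix $e_3,\dots,e_n\in\{2,3,\dots\}\cup\{\infty\}$, with the convention $x_i^\infty=0$, and set
\[
\tilde I=(x_3^{e_3},\dots,x_n^{e_n}),\qquad S=R/\tilde I,\qquad A=S/(y,z).
\]
Thus $S=A[y,z]$ is a free $P$-module. Up to a permutation of the variables, the rings $S$ are the Clements--Lindstr\"om rings of dimension at least two. The polynomial ring is the case $\tilde I=0$. We write $\mm$ also for the ideal of the origin in $S$, and $\mm_\xi$ for the ideal of a closed point $\xi\in\Spec S$.

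We set
\[
q_i=\dim A_i,\qquad p_i=\dim A[y]_i,\qquad h_i=\dim S_i,\qquad d_k=\dim S/\mm^k.
\]
Then $p_i-p_{i-1}=q_i$, $h_i-h_{i-1}=p_i$ and $d_{i+1}-d_i=h_i$, where numbers with negative index are zero.

Let $F=S^r$, with $r\geq1$ and with a basis in degree zero. A \emph{term} of $F$ is a nonzero product of a monomial and a basis vector. A submodule is \emph{monomial} if it is generated by terms. The Hilbert function of a graded module $M$ is denoted by $H_M$.

A submodule $U\subseteq F$ of finite colength $d$ is a point of the Quot scheme $\Quot^d(F)$, which for $r=1$ is the Hilbert scheme of $d$ points of $\Spec S$. The tangent space at $U$ has dimension
\[
t(U)=\dim\Hom_S(U,F/U),
\]
and $t$ is an upper semicontinuous function on $\Quot^d(F)$.

\begin{lemma}\label{lem:LYM}
Let $B$ be the quotient of a polynomial ring by powers of some of the variables. Set $b_i=\dim B_i$ and $b_i'=b_0+\dots+b_i$.
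\begin{enumerate}
\item[(i)] Let $W$ be a set of terms of $B$ of degree $i\geq1$, and let $\partial W$ be the set of their divisors of degree $i-1$. Then $b_i\,|\partial W|\geq b_{i-1}\,|W|$.
\item[(ii)] The ratio $b_{i+1}/b_i$ is non-increasing in the range where $b_i>0$.
\item[(iii)] The ratio $b_i/b_i'$ is non-increasing, and $b_i/b_i'>b_{i+1}/b_{i+1}'$ if $b_i>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is the normalized matching property of a product of chains; see \cite{And,Har}. Infinite chains can be truncated above degree $i$. For a polynomial ring in $v$ variables there is a direct proof. Give the pair $(x^\alpha,x^\alpha/x_j)$ the weight $\alpha_j$. The pairs containing a given term of degree $i$ have total weight $i$, and those containing a given term of degree $i-1$ have total weight $i-1+v$. Hence $i|W|\leq(i-1+v)|\partial W|$, and $ib_i=(i-1+v)b_{i-1}$.

The sequence $(b_i)$ is a convolution of sequences $(1,\dots,1,0,\dots)$ and $(1,1,\dots)$. Convolution preserves log-concave sequences without internal zeros, which gives (ii).

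Item (iii) is clear if $b_{i+1}=0$. Otherwise (ii) gives $b_{i-e}/b_i\leq b_{i+1-e}/b_{i+1}$ for $0\leq e\leq i$. Summing over $e$, we get $b_i'/b_i\leq(b_{i+1}'-b_0)/b_{i+1}$.
\end{proof}

\section{Changes of variables and stable submodules}\label{sec:stable}

A general linear change of variables does not preserve $\tilde I$. As in \cite[Section 5]{BCOS}, we move only variables that do not occur in $\tilde I$, but we allow multiples of the other variables to be added to them.

\begin{definition}\label{def:stable}
A monomial submodule $U\subseteq F$ of finite colength is \emph{stable relative to $\tilde I$}, or simply \emph{stable}, if for every term $w$ of $F$
\[
zw\in U\ \Rightarrow\ x_iw\in U\ \ (i\geq2),\qquad\quad yw\in U\ \Rightarrow\ x_iw\in U\ \ (i\geq3).
\]
\end{definition}

No exchanges among $x_3,\dots,x_n$ are required.

\begin{lemma}\label{lem:colon}
If $U$ is stable, then $(U:z)=(U:\mm)$ and $(U:z)$ is stable.
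\end{lemma}

\begin{proof}
The submodule $(U:z)$ is monomial, so the first implication in Definition~\ref{def:stable} gives the equality. Applying both implications to the term $zw$ shows that they also hold for $(U:z)$.
\end{proof}

\begin{lemma}\label{lem:charfree}
If $U$ is monomial, then $t(U)$ depends only on the set of terms of $U$, and not on the field.
\end{lemma}

\begin{proof}
Since $U$ is a direct sum of monomial ideals, it is enough to consider $\Hom_S(I,S/J)$ for monomial ideals $I,J$ of finite colength. This space is $\mathbb Z^n$-graded. A linear map of degree $\alpha$ sends each term $w\in I$ to $c_w\,wx^\alpha$, where $c_w=0$ unless $wx^\alpha$ is a term outside $J$. The map is $S$-linear if and only if it commutes with each variable. Every resulting condition has the form $c_w=c_{w'}$ or $c_w=0$. The dimension of the space of solutions of such a system does not depend on the field.
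\end{proof}

\begin{proposition}\label{prop:reduction}
For every $U\subseteq F$ of finite colength there is a stable submodule $U'$ of the same colength with $t(U)\leq t(U')$. If $M=F/U$ is supported at the origin, we can also require that $H_{F/U'}(i)=\dim\mm^iM/\mm^{i+1}M$ for all $i$.
\end{proposition}

\begin{proof}
If $M$ is supported at the origin, first replace $U$ with its limit under dilations, which is the submodule of the lowest degree forms of its elements. The quotient becomes $\bigoplus_i\mm^iM/\mm^{i+1}M$. In all cases, next pass to an initial submodule for a term order. Since $\tilde I$ is monomial, these degenerations take place in $\Quot^d(F)$, and they do not decrease $t$. So we may assume that $U$ is monomial, and we must find a stable $U'$ with the same Hilbert function. By Lemma~\ref{lem:charfree}, we may also assume that $\kk$ has characteristic zero.

Let $G$ be the group generated by the rescalings of the variables and of the basis vectors of $F$, and by the substitutions
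\[
z\mapsto z+\sum_{i\geq2}a_ix_i,\qquad y\mapsto y+\sum_{i\geq3}a_i'x_i,\qquad x_i\mapsto x_i\quad(i\geq3).
\]
It is connected and solvable, and it preserves $\tilde I$. So it acts on the projective scheme of graded submodules of $F$ with the Hilbert function of $U$, and $t$ is constant on its orbits. By Borel's fixed point theorem, the closure of the orbit of $U$ contains a fixed point $U'$, and $t(U)\leq t(U')$.

The submodule $U'$ is monomial because it is fixed by the rescalings. It is preserved by the derivations $x_i\partial_z$ for $i\geq2$ and $x_i\partial_y$ for $i\geq3$. In characteristic zero, this means that it is stable.
\end{proof}

\section{Tangent vectors relative to the plane}\label{sec:plane}

Let $U\subseteq F$ have finite colength and let $M=F/U$. We regard $U$ as a submodule of the free $P$-module $F$, and we set
\[
E(U)=\End_P(M),\qquad D(U)=\{\psi\in\Hom_P(F,M)\mid\psi|_U\text{ is $S$-linear}\}.
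\]
The restrictions to $U$ of the maps in $D(U)$ are the tangent vectors along which $M$ stays constant as a $P$-module.

\begin{lemma}\label{lem:plane}
We have $t(U)\leq\dim E(U)+\dim D(U)$.
\end{lemma}

\begin{proof}
Consider the exact sequence
\[
0\to E(U)\to\Hom_P(F,M)\to\Hom_P(U,M)\xrightarrow{\ \delta\ }\Ext^1_P(M,M).
\]
The kernel of $\delta$ on the subspace $\Hom_S(U,M)$ is $D(U)/E(U)$. Since $M$ has finite length over $P$, the alternating sum of the dimensions of the spaces $\Ext^i_P(M,M)$ is zero, and $\Ext^2_P(M,M)$ is dual to $E(U)$. Hence $\dim\Ext^1_P(M,M)=2\dim E(U)$, and
\[
t(U)\leq\dim D(U)-\dim E(U)+2\dim E(U).\qedhere
\]
\end{proof}

We estimate the two summands by means of the numbers
\begin{gather*}
\sigma(U)=\dim M/zM,\qquad\lambda(U)=\dim M/(y,z)M,\\
\mu(U)=\dim F/\bigl((y,z)F+\mm U\bigr).
\end{gather*}
Note that $\sigma(U)$ is also the dimension of $(0:_Mz)=(U:z)/U$.

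\begin{lemma}\label{lem:peel}
If $U$ is stable, then
\begin{align*}
\dim E(U)&\leq\sigma(U)\lambda(U)+\dim E(U:z),\\
\dim D(U)&\leq\sigma(U)\mu(U)+\dim D(U:z).
\end{align*}
\end{lemma}

\begin{proof}
Let $N=(0:_Mz)$, and let $\pi\colon M\to M/N=F/(U:z)$ be the projection. By Lemma~\ref{lem:colon}, $\mm N=0$.

Every $P$-linear endomorphism of $M$ preserves $N$, so there is a linear map $E(U)\to E(U:z)$. Its kernel is $\Hom_P(M,N)=\Hom_\kk(M/(y,z)M,N)$. This proves the first inequality.

Now let $\psi\in D(U)$. For $f\in(U:z)$ and $s\in S$ we have
\[
z\bigl(\psi(sf)-s\psi(f)\bigr)=\psi(szf)-s\psi(zf)=0,
\]
because $\psi$ is $P$-linear and $zf\in U$. Thus $\pi\psi$ is $S$-linear on $(U:z)$, and $\psi\mapsto\pi\psi$ is a linear map $D(U)\to D(U:z)$. If $\pi\psi=0$, then $\psi$ takes values in $N$. In that case it vanishes on $(y,z)F$, being $P$-linear, and on $\mm U$, being $S$-linear on $U$. So the kernel has dimension at most $\sigma(U)\mu(U)$.
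\end{proof}

\begin{theorem}\label{thm:layers}
Let $U$ be stable and set $U_s=(U:z^s)$. Then
\[
t(U)\leq\beta(U):=\sum_{s\geq0}\sigma(U_s)\bigl(\lambda(U_s)+\mu(U_s)\bigr).
\]
\end{theorem}

\begin{proof}
Each $U_s$ is stable by Lemma~\ref{lem:colon}. For large $s$ we have $U_s=F$, and then $E(U_s)$, $D(U_s)$ and $\sigma(U_s)$ vanish. So it suffices to combine Lemma~\ref{lem:plane} with repeated applications of Lemma~\ref{lem:peel}.
\end{proof}

\begin{example}\label{ex:power}
For $j\geq1$, the submodule $\mm^jF$ has $\sigma=rh_{j-1}$, $\lambda=rp_{j-1}$ and $\mu=rp_j$, and $(\mm^jF:z)=\mm^{j-1}F$. Since $p_{j-1}+p_j=h_j-h_{j-2}$, the sum telescopes:
\[
\beta(\mm^kF)=r^2\sum_{j=1}^kh_{j-1}(h_j-h_{j-2})=r^2h_{k-1}h_k.
\]
On the other hand, every linear map $\mm^kF/\mm^{k+1}F\to\mm^{k-1}F/\mm^kF$ defines a tangent vector. Hence $t(\mm^kF)=r^2h_{k-1}h_k$.
\end{example}

\section{Linear sections of stable quotients}\label{sec:sections}

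We now bound $\sigma$, $\lambda$ and $\mu$ in terms of the colength.

\begin{lemma}\label{lem:restriction}
Let $B$, $b_i$ and $b_i'$ be as in Lemma~\ref{lem:LYM}, and let $u$ be a new variable. Let $V\subseteq B[u]^r$ be a monomial submodule such that $uw\in V$ implies $xw\in V$, for every term $w$ and every variable $x$ of $B$. Then $N=B[u]^r/V$ satisfies
\[
H_{N/uN}(i)\leq\frac{b_i}{b_i'}\,H_N(i)\qquad\text{for all }i\geq0.
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $b_i>0$. Let $W$ be the set of terms of $B$ of degree $i$ outside $V$. If $w'$ has degree $i-e$ and divides a term $w\in W$, then $u^ew'\notin V$. Indeed, otherwise $e$ exchanges of $u$ for variables of $B$ would give $w\in V$. By Lemma~\ref{lem:LYM}(i), there are at least $|W|\,b_{i-e}/b_i$ such terms $w'$. Summing over $e=0,\dots,i$ gives $H_N(i)\geq|W|\,b_i'/b_i$.
\end{proof}

\begin{lemma}\label{lem:fill}
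Let $M$ be a graded quotient of $F$ of length $r(d_k+\theta h_k)$, with $k\geq0$ and $0\leq\theta\leq1$. If $\gamma_i=c_i/h_i$ is a non-increasing sequence, then
\[
\sum_{i\geq0}\gamma_iH_M(i)\leq r(c_0+\dots+c_{k-1}+\theta c_k).
\]
If equality holds, $k\geq1$ and $\gamma_{k-1}>\gamma_k$, then $H_M(i)=rh_i$ for all $i<k$.
\end{lemma}

\begin{proof}
Since $0\leq H_M(i)\leq rh_i$, we have
\[
\sum_{i\geq0}(\gamma_i-\gamma_k)H_M(i)\leq r\sum_{i<k}(\gamma_i-\gamma_k)h_i.
\]
Adding $\gamma_k\dim M=r\gamma_k(d_k+\theta h_k)$ to both sides gives the inequality. Under the last hypotheses, $\gamma_i-\gamma_k>0$ for all $i<k$, which gives the second assertion.
\end{proof}

\begin{proposition}\label{prop:sections}
Let $U$ be stable of colength $r(d_k+\theta h_k)$, with $k\geq0$ and $0\leq\theta\leq1$. Then
\begin{gather*}
\sigma(U)\leq r(h_{k-1}+\theta p_k),\qquad\lambda(U)\leq r(p_{k-1}+\theta q_k),\\
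\mu(U)\leq r(p_k+\theta q_{k+1}).
\end{gather*}
If moreover $\theta=1$, $q_k>0$ and $\lambda(U)=rp_k$, then $U=\mm^{k+1}F$.
\end{proposition}

\begin{proof}
Let $M=F/U$. We apply Lemma~\ref{lem:restriction} to $M$ with $u=z$, and then to $M/zM$ with $u=y$. This gives
\[
H_{M/zM}(i)\leq\frac{p_i}{h_i}H_M(i),\qquad H_{M/(y,z)M}(i)\leq\frac{q_i}{h_i}H_M(i).
\]
By Lemma~\ref{lem:LYM}(iii), both $p_i/h_i$ and $q_i/h_i=(q_i/p_i)(p_i/h_i)$ are non-increasing. The first two bounds now follow from Lemma~\ref{lem:fill}.

The number $\mu(U)$ counts the terms of $A^r$ all of whose proper divisors lie outside $U$. There are $r$ of them in degree zero. In degree $i+1$ there are none if $q_{i+1}=0$. Otherwise, by Lemma~\ref{lem:LYM}(i), their number is at most
\[
\frac{q_{i+1}}{q_i}H_{M/(y,z)M}(i)\leq\frac{q_{i+1}}{h_i}H_M(i).
\]
The sequence $q_{i+1}/h_i$ is non-increasing by Lemma~\ref{lem:LYM}(ii) and (iii). So Lemma~\ref{lem:fill} gives $\mu(U)\leq r+r(q_1+\dots+q_k+\theta q_{k+1})$, which is the third bound.

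For the last assertion, the colength is $rd_{k+1}$, and $q_k/h_k>q_{k+1}/h_{k+1}$ by Lemma~\ref{lem:LYM}(iii). We use Lemma~\ref{lem:fill} with $c_i=q_i$ and with $(k+1,0)$ in place of $(k,\theta)$. Equality holds there, so $H_M(i)=rh_i$ for $i\leq k$. These values already add up to the length of $M$.
\end{proof}

The next lemma is what allows us to sum over the layers.

\begin{lemma}\label{lem:sum}
Let $\omega_{-1}\leq\omega_0\leq\omega_1\leq\cdots$ be real numbers. Let $\Omega$ be the continuous function on $[0,\infty)$ with $\Omega(0)=0$ and with slope $\omega_k$ on each interval $[d_k,d_{k+1}]$, $k\geq0$. Let $U$ be stable of colength $d=r(d_k+\theta h_k)$, with $0<\theta\leq1$, and write $\sigma=\sigma(U)$. Then
\[
\sigma\cdot r\bigl((1-\theta)\omega_{k-1}+\theta\omega_k\bigr)\leq r^2\Omega\Bigl(\frac dr\Bigr)-r^2\Omega\Bigl(\frac{d-\sigma}r\Bigr).
\]
The inequality is strict if $\theta<1$ and $\omega_{k-1}<\omega_k$.
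\end{lemma}

\begin{proof}
Set $\ell=\sigma/r$. By Proposition~\ref{prop:sections},
\[
0<\ell\leq h_{k-1}+\theta p_k\leq h_k,
\]
and the last inequality is strict if $\theta<1$. The interval $[d/r-\ell,\,d/r]$ meets $[d_k,d_{k+1}]$ in a segment of length $\min\{\ell,\theta h_k\}$. This length is at least $\theta\ell$, and it is greater than $\theta\ell$ if $\theta<1$. Since $\ell-\theta h_k\leq(1-\theta)h_{k-1}$, the rest of the interval lies in $[d_{k-1},d_k]$, and it is empty if $k=0$. Hence the mean slope of $\Omega$ on the interval is at least $(1-\theta)\omega_{k-1}+\theta\omega_k$, with strict inequality in the stated case.
\end{proof}

\section{The most singular point}\label{sec:main}

\subsection{The bound over a quotient ring}
Let $\tau$ be the function $\Omega$ of Lemma~\ref{lem:sum} for the sequence $\omega_k=p_k+p_{k+1}$. It is convex and piecewise linear, and $\tau(d_k)=h_{k-1}h_k$ by the telescoping sum in Example~\ref{ex:power}.

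\begin{theorem}\label{thm:main}
Let $U\subseteq F=S^r$ be any submodule of colength $d$, and let $k\geq0$ be such that $rd_k<d\leq rd_{k+1}$. Then
\[
t(U)\leq r^2\tau(d/r)=r^2h_{k-1}h_k+r(p_k+p_{k+1})(d-rd_k).
\]
Equality holds if $U=\mm_\xi^{k+1}F$ for a closed point $\xi$ of $\Spec S$. If $A_k\neq0$, it holds in no other case.
\end{theorem}

\begin{proof}
Write $d=r(d_k+\theta h_k)$ with $0<\theta\leq1$, and assume first that $U$ is stable. Proposition~\ref{prop:sections} gives
\[
\lambda(U)+\mu(U)\leq r\bigl((1-\theta)\omega_{k-1}+\theta\omega_k\bigr).
\]
The submodule $(U:z)$ is stable of colength $d-\sigma(U)<d$, and $\beta(F)=0$. By induction on $d$ and Lemma~\ref{lem:sum}, we obtain
\[
\beta(U)=\sigma(U)\bigl(\lambda(U)+\mu(U)\bigr)+\beta(U:z)\leq r^2\tau(d/r).
\]
Theorem~\ref{thm:layers} now gives the inequality for stable submodules, and Proposition~\ref{prop:reduction} extends it to all submodules.

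The translations along $y$, $z$ and the variables with $e_i=\infty$ act transitively on the closed points of $\Spec S$. So equality holds at $\mm_\xi^{k+1}F$ by Example~\ref{ex:power}.

Conversely, assume that equality holds and that $q_k>0$. We distinguish three cases.

\emph{The submodule $U$ is stable.} We have $\omega_k-\omega_{k-1}=q_k+q_{k+1}>0$, so Lemma~\ref{lem:sum} forces $\theta=1$. The bounds for $\lambda(U)$ and $\mu(U)$ must both be attained, and so $U=\mm^{k+1}F$ by Proposition~\ref{prop:sections}.

\emph{The module $M=F/U$ is supported at one point.} We may assume that this point is the origin. The stable submodule $U'$ of Proposition~\ref{prop:reduction} also gives equality, hence $U'=\mm^{k+1}F$. Then $\mm^{k+1}M=\mm^{k+2}M$, so $\mm^{k+1}M=0$. Thus $U\supseteq\mm^{k+1}F$, and the two submodules have the same colength.

\emph{The module $M$ is supported at two or more points.} Let $U_\xi$ be the kernel of the map from $F$ to the summand of $M$ supported at $\xi$, and let $r\delta_\xi$ be its colength. Set $\delta=d/r=\sum_\xi\delta_\xi$. Since $\tau$ is convex and $\tau(0)=0$, the function $\tau(x)/x$ is non-decreasing, and
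\[
t(U)=\sum_\xi t(U_\xi)\leq r^2\sum_\xi\tau(\delta_\xi)\leq r^2\tau(\delta).
\]
Both inequalities must be equalities. As $q_j>0$ for all $j\leq k$, the previous case applies to each $U_\xi$ and gives $\delta_\xi\geq d_1=1$. Hence $\delta\geq2$ and $k\geq1$. But then $q_1>0$, so $\omega_1>\omega_0$ and $\tau(x)/x$ is strictly increasing for $x\geq1$. The second inequality is therefore strict, a contradiction.
\end{proof}

\subsection{Smooth varieties}
We now take $\tilde I=0$ and $r=1$, so that $h_k=\binom{n+k-1}{n-1}$ and $d_k=\binom{n+k-1}{n}$.

\begin{corollary}[Brian\c con--Iarrobino conjecture]\label{cor:BI}
Let $Y$ be a smooth quasi-projective variety of dimension $n\geq2$, and let $d=\binom{n+k-1}{n}$ with $k\geq1$. For every $Z\in\Hilb^d(Y)$,
\[
\dim T_Z\Hilb^d(Y)\leq\binom{n+k-1}{n-1}\binom{n+k-2}{n-1}.
\]
Equality holds if $Z$ is defined by the $k$-th power of the ideal of a point. For $n\geq3$, it holds only in this case.
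\end{corollary}

\begin{proof}
The tangent space is a direct sum over the support of $Z$, and each summand depends only on the ideal of $Z$ in the completed local ring of $Y$. So we may take $Y=\mathbb A^n$ and apply Theorem~\ref{thm:main}. If $n\geq3$, all graded components of $A$ are nonzero.
\end{proof}

\begin{corollary}\label{cor:asymptotic}
For fixed $n\geq2$, the largest dimension $t_n(d)$ of a tangent space of $\Hilb^d(\mathbb A^n)$ satisfies
\[
\lim_{d\to\infty}\frac{t_n(d)}{d^{\,2-2/n}}=\frac{n^2}{(n!)^{2/n}}.
\]
\end{corollary}

\begin{proof}
Adding a disjoint reduced point shows that $t_n(d)$ increases with $d$. Hence $h_{k-1}h_k\leq t_n(d)\leq h_kh_{k+1}$ for $d_k\leq d\leq d_{k+1}$. It remains to use $h_k\sim k^{n-1}/(n-1)!$ and $d_k\sim k^n/n!$.
\end{proof}

\begin{remark}
We do not determine $t_n(d)$ for the colengths strictly between $d_k$ and $d_{k+1}$. For $n\geq3$, Theorem~\ref{thm:main} shows that $t_n(d)<\tau(d)$ for all of them.
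\end{remark}

\begin{example}
The theorem needs two free variables. Let $S'=\kk[x,z]/(x^2)$. Three distinct reduced points of $\Spec S'$ give a tangent space of dimension $6$. The ideal $\mm^2=(xz,z^2)$ also has colength $3$. The relations $x\cdot xz=0$ and $z\cdot xz=x\cdot z^2$ force every homomorphism $\mm^2\to S'/\mm^2$ to take values in $\mm/\mm^2$, so its tangent space has dimension $4$.
\end{example}

\section{Higher extension modules}\label{sec:ext}

In this section $\kk$ has characteristic zero and $\tilde I=0$, so that $F=R^r$. We fix $k\geq1$ and set $M^\circ=F/\mm^kF$. We compare $R$ with all the subrings $R_j=\kk[x_1,\dots,x_j]$, where $2\leq j\leq n$.

For an $R$-module $M$ of finite length, let $c_j(M)=\dim\End_{R_j}(M)$. Recall that $\Ext^\bullet_{R_j}(M,M)$ is the cohomology of the Koszul complex of the commuting operators $\ad x_1,\dots,\ad x_j$ on $\End_\kk(M)$. It follows that these dimensions are upper semicontinuous in flat families, and the trace pairing shows that $\Ext^i_{R_j}(M,M)$ is dual to $\Ext^{j-i}_{R_j}(M,M)$.

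\begin{lemma}\label{lem:ext}
For every $R$-module $M$ of finite length, there is a coefficientwise inequality of polynomials in $v$
\[
\sum_{0<i<n}\dim\Ext^i_R(M,M)\,v^i\leq\sum_{j=2}^nc_j(M)\,(v+v^{j-1})(1+v)^{n-j}.
\]
It is an equality for $M=M^\circ$.
\end{lemma}

\begin{proof}
Set $c_j=c_j(M)$ and $Q_j=\sum_{0<i<j}\dim\Ext^i_{R_j}(M,M)\,v^i$. As in the proof of Lemma~\ref{lem:plane}, $Q_2=2c_2v$. Let $2\leq j<n$, and let $\kappa_i$ be the common dimension of the kernel and the cokernel of $\ad x_{j+1}$ on $\Ext^i_{R_j}(M,M)$. The long exact sequence of Koszul cohomology gives
\[
\dim\Ext^i_{R_{j+1}}(M,M)=\kappa_i+\kappa_{i-1}.
\]
Taking $i=0$ and $i=j+1$, and using duality, we find $\kappa_0=\kappa_j=c_{j+1}$. Therefore
\[
Q_{j+1}\leq(1+v)Q_j+c_{j+1}(v+v^j),
\]
with equality if $\ad x_{j+1}$ vanishes on $\Ext^i_{R_j}(M,M)$ for $0<i<j$. The inequality follows by induction on $j$.

Since $\ad x_{j+1}$ has degree one, equality for $M^\circ$ follows if $\Ext^i_{R_j}(M^\circ,M^\circ)$ is concentrated in degree $-i$ for $0<i<j$. Let $\mathfrak n=(x_1,\dots,x_j)\subset R_j$. As a graded $R_j$-module, $M^\circ$ is a direct sum of modules $(R_j/\mathfrak n^a)(a-k)$ with $1\leq a\leq k$. So we must show that $\Ext^i_{R_j}(R_j/\mathfrak n^a,R_j/\mathfrak n^b)$ is concentrated in degree $b-a-i$.

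Let $L_\bullet$ be the minimal free resolution of $R_j/\mathfrak n^a$. For $i\geq1$, the module $L_i$ is generated in degree $a+i-1$. Hence $\Hom(L_i,R_j/\mathfrak n^b)$ vanishes in degrees greater than $b-a-i$. In degrees less than $b-a-i$, the complexes $\Hom(L_\bullet,R_j/\mathfrak n^b)$ and $\Hom(L_\bullet,R_j)$ agree in positions $i-1$, $i$ and $i+1$. The second complex is exact in position $i<j$, and this proves the claim.
\end{proof}

A monomial submodule $U\subseteq F$ is \emph{strongly stable} if $x_jw\in U$ implies $x_iw\in U$ for all terms $w$ and all $i>j$. If it has finite colength, then it is stable, and $(U:z)$ is again strongly stable.

\begin{lemma}\label{lem:centralizer}
If $U$ is strongly stable of colength $rd_k$, then $c_j(F/U)\leq c_j(M^\circ)$ for $2\leq j\leq n$.
\end{lemma}

\begin{proof}
Fix $j$. Let $g_i=\dim\kk[x_{j+1},\dots,x_n]_i$, set $\omega_i=g_0+\dots+g_i$ and $\omega_{-1}=0$, and let $\Omega$ be the corresponding function of Lemma~\ref{lem:sum}. We show by induction on $d$ that $c_j(M)\leq r^2\Omega(d/r)$ whenever $M=F/U$ and $U$ is strongly stable of colength $d$.

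Write $d=r(d_l+\theta h_l)$ with $0<\theta\leq1$, and set $\overline M=M/(x_1,\dots,x_j)M$. The first part of the proof of Lemma~\ref{lem:peel}, with $R_j$ in place of $P$, gives
\[
c_j(M)\leq\sigma(U)\dim\overline M+c_j\bigl(F/(U:z)\bigr).
\]
Applying Lemma~\ref{lem:restriction} successively with $u=x_1,\dots,x_j$, we get $H_{\overline M}(i)\leq(g_i/h_i)H_M(i)$. The sequence $g_i/h_i$ is a product of $j$ non-negative sequences, each non-increasing by Lemma~\ref{lem:LYM}(iii). So Lemma~\ref{lem:fill} gives $\dim\overline M\leq r((1-\theta)\omega_{l-1}+\theta\omega_l)$, and Lemma~\ref{lem:sum} completes the induction.

Finally, $M^\circ$ is the direct sum of the cyclic $R_j$-modules generated by the terms $w$ of degree less than $k$ that involve only $x_{j+1},\dots,x_n$. An endomorphism is obtained by sending each $w$ to an arbitrary element of $\mm^{\deg w}M^\circ$. Hence
\[
c_j(M^\circ)\geq r^2\sum_{i<k}h_i\omega_i=r^2\Omega(d_k).\qedhere
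\]
\end{proof}

\begin{theorem}\label{thm:ext}
Let $\kk$ have characteristic zero. If $M$ is a quotient of $R^r$ of length $r\binom{n+k-1}{n}$, then for every $i$
\[
\dim\Ext^i_R(M,M)\leq\dim\Ext^i_R(M^\circ,M^\circ).
\]
\end{theorem}

\begin{proof}
We degenerate $M$ as in Proposition~\ref{prop:reduction}, now using all triangular changes of variables. By semicontinuity, we may then assume that $M=F/U$ with $U$ strongly stable. For $i=0$ and $i=n$ the dimension is $c_n(M)$, and Lemma~\ref{lem:centralizer} applies. For $0<i<n$, the right-hand side in Lemma~\ref{lem:ext} has non-negative coefficients in the numbers $c_j(M)$. By Lemma~\ref{lem:centralizer}, it does not decrease when $M$ is replaced with $M^\circ$, and for $M^\circ$ it equals the left-hand side.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:main} we reached positive characteristic through Lemma~\ref{lem:charfree}. That lemma concerns only the tangent space, and we do not know whether Theorem~\ref{thm:ext} holds in every characteristic.
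\end{remark}

\end{document}
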